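# Quasilinear Neumann and critical Robin problems: classification without conditions at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<n$. We classify all positive solutions of the Neumann problem for $\Delta_p u+f(u)=0$ when $f(t)/t^{p^*-1}$ is nonincreasing, or when $f$ is positive and satisfies the Pohozaev inequality. The result holds in every convex domain, bounded or not, with an anisotropic norm, and on every complete manifold with nonnegative Ricci curvature and convex boundary. We also extend to all $p$ the Li–Zhu classification for the critical Robin problem in a half-space, including the Euler–Lagrange equation of the Sobolev trace inequality. No energy, growth or boundedness condition is imposed.

## 1. Introduction

Throughout, $1<p<n$ and
$$p'=\frac p{p-1},\quad p^*=\frac{np}{n-p},\quad p_*=\frac{(n-1)p}{n-p},\quad \alpha=\frac{n-p}{p-1},\quad k=(n-1)p'=n+\alpha .$$
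We work in one of two settings.

**(E)** $X$ is the closure of an open convex set $\Omega\subseteq\mathbb R^n$. The norm $H$ is positively one-homogeneous and not necessarily even. Away from $0$ it is positive and $C^2$, with $D^2(H^2)$ positive definite. Its dual is $H_0(x)=\sup_{H(\xi)=1}x\cdot\xi$.

**(R)** $X$ is a complete connected Riemannian $n$-manifold with $\mathrm{Ric}\ge0$. Its boundary is empty, or smooth with $\mathrm{II}\ge0$. Here $H=H_0=|\cdot|$.

Put $a=\nabla(H^p/p)$. The words "local" and "compact support" refer to $X$, so test functions need not vanish on $\partial X$. A *solution* is a positive weak solution in $C(X)\cap W^{1,p}_{\rm loc}(X)$. A *bubble* is a function
$$u(x)=\big(A+B\,H_0(x_0-x)^{p'}\big)^{-\frac{n-p}p},\qquad A\ge0,\ B>0 .$$

**Theorem 1 (Neumann problem).** *Let $X$ be as in (E) or (R). Let $f\in C((0,\infty))$ satisfy one of the following:*

* **(A)** *$f(t)/t^{p^*-1}$ is nonincreasing;*
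* **(B)** *$f>0$ and $tf(t)\le p^*\int_0^tf$ for all $t>0$.*

*Suppose that*
$$\operatorname{div}a(\nabla u)+f(u)=0\ \text{ in }X,\qquad a(\nabla u)\cdot\nu=0\ \text{ on }\partial X$$
*has a nonconstant solution $u$. Then $X$ is a convex cone with a vertex $x_0$; in case (R) it is isometric to $\mathbb R^n$ or to a half-space. Moreover $u$ is a bubble centred at $x_0$ with $A>0$, and $f(t)=n\alpha^{p-1}AB^{p-1}t^{p^*-1}$ on $(0,\max u]$.*

**Theorem 2 (critical Robin problem).** *Let $X=\{x_n\ge0\}$ and let $H$ be as in (E). Suppose that $\lambda>0$ and $\mu\in\mathbb R$, or that $\lambda=0$ and $\mu>0$. Then every solution of*
$$\operatorname{div}a(\nabla u)+\lambda u^{p^*-1}=0\ \text{ in }X,\qquad a(\nabla u)\cdot\nu=\mu u^{p_*-1}\ \text{ on }\partial X$$
*is a bubble, with $\lambda=n\alpha^{p-1}AB^{p-1}$ and $\mu=-(\alpha B)^{p-1}(x_0)_n$.*

### Previous results

Ciraolo, Corso and Roncoroni [1] proved Theorem 1 under (A) for bounded solutions in bounded convex domains. On unbounded spaces the best results we know are the following.

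* **The semilinear equation in $\mathbb R^n$.** The classical theorems are in [3, 4, 5, 6]. The preprint [13] replaces (A) by an integral condition when $f>0$. We claim no novelty in this case.
* **General $p$, no boundary.** Serrin and Zou [7] treated strictly subcritical $f$. After partial results such as [8, 9], Zhang [10] classified all solutions in $\mathbb R^n$ when (A) holds and $f$ lies between two positive multiples of $t^{p^*-1}$. For the pure critical power, Le [11] treated anisotropic norms in $\mathbb R^n$, and [12] treated complete manifolds with $\mathrm{Ric}\ge0$.
* **The Neumann problem.** The critical power was treated under a finite-energy assumption in convex cones [2] and on manifolds with convex boundary [15]. Chen, Dai, Gui and Luo [14] removed this assumption in cones for the Euclidean norm and $p>(n+1)/3$. They also proved subcritical Liouville theorems in cones.
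* **The critical Robin problem.** For the Laplacian, Theorem 2 is due to Li and Zhu [16]; see also [17, 18]. The proofs without decay assumptions use the Kelvin transform, which is unavailable for $p\ne2$. For general $p$, Nazaret [19] found the extremals of the trace inequality, and Zhou [20] classified finite-energy solutions.

### What is new

Theorem 2 removes the finite-energy assumption for every $p$ and every norm. Theorem 1 does the same in convex cones and on manifolds with convex boundary, and it shows that no other convex domain carries a nonconstant solution. It also needs neither strict subcriticality nor comparability of $f$ with a power. To our knowledge this is new for $p\neq2$ even in $\mathbb R^n$.

Both proofs start from a divergence inequality of Obata type (Lemma 4), as in [1, 2, 3, 7]. The difficulty is to control cutoff errors with no information at infinity.

For Theorem 2 we evaluate the cutoff at the *centre of the bubble that osculates $u$ at $x$*, instead of at $x$. The derivative of this centre is controlled by the tensor that the inequality estimates, so the main error is absorbed.

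For Theorem 1 we show that an almost maximum of a $P$-function forces almost conical behaviour at the next scale. The maximum principle then carries this to all larger scales. For earlier uses of $P$-functions in such problems see [9, 10, 21].

**Remark.** Absorbing Robin conditions on bounded domains do not give rigidity. For $n\ge3$, the function $u=2-|x|^2$ solves $\Delta u+2n=0$ in the unit ball with $\partial_\nu u+2u^2=0$. Thus the Robin theorem in the March 2020 version of [1] cannot hold as stated. We use no result of [1].

## 2. Preliminaries

From now on we replace $H$ by $H(-\,\cdot)$. The weak formulation becomes
$$-\int a(-\nabla u)\cdot\nabla\varphi=\int f(u)\varphi+\mu\int_{\partial X}u^{p_*-1}\varphi,\qquad\varphi\in\mathrm{Lip}_c(X),\tag{1}$$
with $\mu=0$ in Theorem 1 and $f(t)=\lambda t^{p^*-1}$ in Theorem 2. Bubbles now involve $H_0(x-x_0)$. A constant is *structural* if it depends only on $n,p,H$. The eigenvalues of $Da(\xi)$ are comparable to $|\xi|^{p-2}$, so $a$ is strictly monotone. Also $H_0(a(\xi))=H(\xi)^{p-1}$.

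Let $d(x,y)$ be $H_0(y-x)$ in (E) and the Riemannian distance in (R). Then $d(y,x)\le\Theta d(x,y)$ with $\Theta\geq1$ structural. Put $B(x,r)=\{y\in X:d(x,y)<r\}$, and write $\langle\cdot\rangle_B$ for the average over $B$. We use three standard facts.

* **(G1)** For $d=d(x,\cdot)$ and $0\le\varphi\in\mathrm{Lip}_c(X)$, we have $\int d\,a(\nabla d)\cdot\nabla\varphi\ge-n\int\varphi$.
* **(G2)** The ratio $|B(x,r)|/r^n$ is nonincreasing and structurally bounded. On balls of radius $r$, $\langle|z-\langle z\rangle_B|\rangle_B\le Cr\langle|\nabla z|\rangle_B$.
* **(G3)** Let $z\ge0$ be a weak subsolution in $B=B(x,r)$ of a uniformly elliptic equation $\operatorname{div}(\mathcal A\nabla z)=0$, with the natural boundary condition on $\partial X$. Then $\operatorname{ess\,sup}_{B(x,r/2)}z^2\le C\langle z^2\rangle_B$, where $C$ also depends on the ellipticity.

In (E), (G1) follows from $d\,a(\nabla d)(y)=y-x$ and convexity. In (R), minimizing geodesics between interior points stay in the interior and $X$ is a $CD(0,n)$ space [22], so the usual comparison proofs apply. Fact (G3) follows from (G2) by Moser iteration [23].

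For a vector field $W$, let $\nabla W$ be the map $\xi\mapsto\nabla_\xi W$, and set
$$\mathfrak B(W,\varphi)=\int(\nabla_WW-W\operatorname{div}W)\cdot\nabla\varphi+\varphi\big(\operatorname{tr}[(\nabla W)^2]-(\operatorname{div}W)^2+\mathrm{Ric}(W,W)\big).$$
The product rule gives $\mathfrak B(\psi W,\varphi)=\mathfrak B(W,\psi^2\varphi)$ for locally Lipschitz $\psi$. The following proposition is proved in Section 7.

**Proposition 3.** *Let $\omega$ be a constant vector, with $\omega=0$ in (R). Let $w\in W^{1,p}_{\rm loc}(X)$ and $g\in L^\infty_{\rm loc}(X)$. Suppose that $W=a(\nabla w)-\omega$ satisfies $\int W\cdot\nabla\varphi=-\int g\varphi$ for all $\varphi\in \mathrm{Lip}_c(X)$. Then $W\in L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}(X)$, and $\mathfrak B(W,\varphi)\le0$ for all $0\le\varphi\in\mathrm{Lip}_c(X)$.*

Assume that $\mathcal F(t)=\int_0^tf$ is finite; for Theorem 1 this is justified in Section 4. Define
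$$h(t)=\tfrac1n\alpha^{1-p}t^nf(t^{-\alpha}),\qquad F(t)=p'\alpha^{-p}t^k\mathcal F(t^{-\alpha}).$$
Then
$$tF'(t)=kF(t)-np'h(t).\tag{2}$$
Put $\mu_0=\alpha^{1-p}\mu$ and $\omega=\mu_0e_n$, so that $\omega=0$ in Theorem 1. Set
$$b=u^{-1/\alpha},\qquad Z=b\,a(\nabla b),\qquad W=Z-\omega,\qquad S=H(\nabla b)^p=b^{-p'}H_0(Z)^{p'},$$
$$T=S+h(b),\qquad P=S+F(b),\qquad N=P-T,$$
$$E=\nabla Z-T\,\mathrm{Id},\qquad Y=EW+(n-1)NW .$$
The shift by $\omega$ is in the spirit of [18, 20].

**Lemma 4.** *The function $b$ is locally Lipschitz, and $Z,P\in L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}(X)$. For every bounded, nonnegative, compactly supported $\varphi\in W^{1,2}(X)$,*
$$\int W\cdot\nabla\varphi=-n\int T\varphi,\tag{3}$$
$$\int\varphi\, b^{-k}\big(c|E|^2+n(n-1)TN\big)\le-\int b^{-k}\,Y\cdot\nabla\varphi,\tag{4}$$
*with $c>0$ structural. Moreover, almost everywhere,*
$$b\nabla P=p'\big(E^{\mathsf T}+(n-1)N\,\mathrm{Id}\big)\nabla b .\tag{5}$$
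*If $\omega=0$, then $Y=\nabla P=0$ a.e. on $\{\nabla b=0\}$, and elsewhere*
$$Y=p^{-1}b^2\,Da(\nabla b)\nabla P.\tag{6}$$

*Proof.* We have $a(-\nabla u)=\alpha^{p-1}b^{-n}Z$ and $u^{p_*-1}=b^{-n}$. Testing (1) with $b^n\varphi$ gives (3). Note that $Z=a(\nabla v)$ for $v=b^{p'}/p'$.

For Theorem 1, apply Proposition 3 to $-u$ and multiply the field by $\alpha^{1-p}b^n$. For Theorem 2, $u$ is $C^1$ up to the boundary by the local conormal estimates of [24]. Hence $T$ is locally bounded and Proposition 3 applies to $v$. In both cases $Z$ has the stated regularity and $\mathfrak B(W,\cdot)\le0$.

The gradient of $H_0^{p'}/p'$ at $Z$ is $\nabla v$. Therefore $b\nabla S=p'((\nabla Z)^{\mathsf T}-S\,\mathrm{Id})\nabla b$, and (2) gives (5).

In the interior $v$ is $C^1$. On the open set $\{Z\ne0\}$ it is $W^{2,2}_{\rm loc}$, because $a^{-1}$ is $C^1$ away from $0$. There $\nabla Z=M\nabla^2v$ with $M=Da(\nabla v)$. Hence $M^{-1/2}EM^{1/2}$ is symmetric, which gives $\operatorname{tr}(E^2)\ge c|E|^2$ and $ME^{\mathsf T}=EM$. The last identity, (5) and $Da(\xi)\xi=(p-1)a(\xi)$ give (6). On $\{Z=0\}$ we have $\nabla Z=0$ a.e., so $T=0$ and $E=0$ a.e. there.

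Finally, $\nabla_WW-W\operatorname{div}W=Y-(n-1)PW$. For Lipschitz $\varphi$, the inequality $\mathfrak B(W,\varphi b^{-k})\le0$ and (3) yield
$$\int Y\cdot\nabla(\varphi b^{-k})+\int\varphi b^{-k}\big(\operatorname{tr}(E^2)+n(n-1)TN+(n-1)W\cdot\nabla P\big)\le0 .$$
By (5), $kY\cdot\nabla b/b=(n-1)W\cdot\nabla P$. The terms containing $W\cdot\nabla P$ therefore cancel, and (4) follows. General $\varphi$ are obtained by approximation. ∎

## 3. Proof of Theorem 2

Here $F=h=\lambda_0t^{-p'}$ with $\lambda_0=\alpha^{1-p}\lambda/n$. Thus $N=0$, $P=T\geq0$ and
$$H_0(Z)^{p'}+\lambda_0=b^{p'}T,\qquad |Z|\,|\nabla T|\le C|E|\,T.\tag{7}$$
The inequality follows from (5) and $|Z||\nabla b|/b\le CS\le CT$. In this section constants may depend on $u,\lambda,\mu$, but not on $R$.

**Step 1: a barrier.** Suppose that $\overline B(y,r)$ lies in the open half-space, that $b\le Kr$ on it, and that $K^py_n\ge-\mu_0$. We claim that
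$$b\le K\,d(y,\cdot)\quad\text{outside }B(y,r).\tag{8}$$
Write $d=d(y,\cdot)$ and $\psi=(Kd)^{-\alpha}$. The field $a(-\nabla\psi)=\alpha^{p-1}K^p(Kd)^{-n}(x-y)$ is divergence free away from $y$. For $\delta>0$ let $\varphi=(\psi-\delta-u)_+$ outside $B(y,r)$, and $\varphi=0$ inside. This function has compact support, and (1) gives
$$\int\big(a(-\nabla u)-a(-\nabla\psi)\big)\cdot\nabla\varphi\le-\alpha^{p-1}\int_{\partial X}\big(\mu_0b^{-n}+K^py_n(Kd)^{-n}\big)\varphi\le0 ,$$
since $b>Kd$ where $\varphi>0$. By strict monotonicity $\varphi=0$, which proves (8). Taking $K$ large, we obtain
$$b(x)\le C(1+|x|).\tag{9}$$

**Step 2: the cutoff.** Let $R\ge1$, $\rho(x)=(R-|x|)_+$, $m=2n+1$ and $0<\varepsilon\le\frac12$. Define
$$V=\frac{\varepsilon\rho\,Z}{\max\{\varepsilon\rho T,\,1+|Z|\}},\qquad\Psi(x)=x-V(x),\qquad \mathcal G=\{\rho>0,\ \varepsilon\rho T<1+|Z|\}.$$
Then $V\in W^{1,2}$ and $|V|\le\varepsilon\rho$.

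On $\{\rho>0\}\setminus\mathcal G$ we have $\Psi=x-Z/T$, which is the centre of the osculating bubble. There
$$\nabla\Psi=-E/T+Z\otimes\nabla T/T^2,$$
so $|\nabla\Psi|\le C|E|/T$ by (7). On $\mathcal G$ we have $V=\varepsilon\rho Z/(1+|Z|)$ and $|\nabla Z|\le|E|+CT$. Thus, a.e. in $\{\rho>0\}$,
$$|\nabla\Psi|\le\frac{C\varepsilon\rho|E|}{1+|Z|}+C\,\mathbf 1_{\mathcal G},$$
with $C$ independent of $\varepsilon$.

Use $\varphi=(\rho\circ\Psi)^m$ in (4). Since $\rho/2\le\rho\circ\Psi\le2\rho$ and $|Y|\le C|E|(1+|Z|)$, the finite quantity $I=\int\rho^mb^{-k}|E|^2$ satisfies
$$I\le C\varepsilon I+C\int_{\mathcal G}\rho^{m-1}b^{-k}|E|(1+|Z|).$$
Fix $\varepsilon$ small. By Cauchy–Schwarz,
$$I\le C\int_{\mathcal G}\rho^{m-2}b^{-k}(1+|Z|)^2.\tag{10}$$

**Step 3: a pointwise bound for the error.** Let $\mathcal G_0=\emptyset$ if $\lambda>0$, and $\mathcal G_0=\mathcal G\cap\{|Z|<\mu_0/2\}$ if $\lambda=0$. On $\mathcal G\setminus\mathcal G_0$, (7) gives
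$$(1+|Z|)^{p'}\le Cb^{p'}T\le Cb^{p'}(1+|Z|)/\rho .$$
Hence $1+|Z|\le Cb^p\rho^{1-p}$, and in particular $b\ge c\rho^{1/p'}$. The integrand in (10) is then at most $C\rho^{m-2p}b^{2p-k}$. If $k\ge2p$, this is at most $C\rho^{m-n-1}$. If $k<2p$, it is at most $CR^{m-k}$ by (9). Therefore
$$I\le C\big(R^{m-1}+R^{m-\alpha}\big)+C\int_{\mathcal G_0}\rho^{m-2}b^{-k}.\tag{11}$$

**Step 4: the remaining term when $\lambda=0$.** Now $\mu_0>0$. Let $y_n>0$. The interior Harnack inequality gives $b\le Cb(y)$ on $\overline B(y,cy_n)$, so (8) gives
$$b(x)\le Cb(y)\quad\text{for }x\in X,\ |x-y|\le3y_n.\tag{12}$$
Test (1) with $\eta^pu^{1-p}$, where $\eta$ is a cutoff between radii $y_n$ and $2y_n$ around $(y',0)$. This gives $\int_{\partial X}\eta^pb^{-p}\le Cy_n^{n-p}$. With (12) we get $b(y)\ge c\,y_n^{1/p'}$.

Let $0<\theta\le\frac12$. By the last bound, the part of $\mathcal G_0$ where $x_n\ge\theta\rho(x)$ contributes at most $C_\theta R^{m-1}$ to (11).

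Consider the part where $x_n<\theta\rho(x)$. We have $Z_n=\mu_0$ on $\partial X$ and $\partial_nZ_n=E_{nn}+T\ge-|E|$. So for a.e. $x\in\mathcal G_0$,
$$\mu_0/2\le\int_0^{x_n}|E|(x',t)\,dt.$$
On this segment $\rho(x)/2\le\rho(x',t)\le2\rho(x)$. Cauchy–Schwarz and (12) give
$$(\rho^{m-2}b^{-k})(x)\le C\theta\int_0^{\infty}(\rho^{m-1}b^{-k}|E|^2)(x',t)\,\mathbf 1_{\{x_n\le2\theta\rho(x',t)\}}\,dt .$$
Integrating in $x$, this part contributes at most $C\theta^2I$. It is absorbed when $\theta$ is small.

**Step 5: conclusion.** In all cases $I\le C(R^{m-1}+R^{m-\alpha})$. Dividing by $R^m$ and letting $R\to\infty$ gives $E=0$. By (5), $T$ is constant. It is positive by (7), because $\lambda_0>0$ or $Z_n=\mu_0>0$ on $\partial X$. Hence $Z=T(x-x_0)$ with $-T(x_0)_n=\mu_0$, and (7) reads
$$b^{p'}=\lambda_0/T+T^{p'-1}H_0(x-x_0)^{p'}.$$
This is the asserted bubble. ∎

## 4. Theorem 1: reductions and a radial inequality

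By Proposition 3, $u$ is locally Lipschitz.

**The sign of $f(u)$.** We claim that $f(u)\ge0$. Only (A) needs an argument. If $f(t_1)<0$, then $f(t)\le-ct^{p^*-1}$ for $t\ge t_1$. Put $z=(u-t_1)_+$ and $m=p(p^*+1)/(p^*-p)>n$. Test (1) with $z^2\eta^m$, where $\eta$ is a cutoff at scale $R$. Young's inequality gives
$$\int z^{p^*+1}\eta^m\le C\int z^{p+1}\eta^{m-p}|\nabla\eta|^p,\qquad\text{hence}\qquad\int z^{p^*+1}\eta^m\le CR^{n-m}.$$
So $u\le t_1$ whenever $f(t_1)<0$. The claim follows by continuity of $f$.

If $X$ is compact, testing with $1$ gives $f(u)=0$, and then $u$ is constant. So assume that $X$ is noncompact and $u$ is nonconstant.

Fix $x\in X$ and let $U(r)=\min_{\overline B(x,r)}u$. This function is nonincreasing and locally Lipschitz. Where it is differentiable, put $J=r^{n-1}|U'|^{p-1}$.

**Lemma 5.** *$J$ is nondecreasing, and $J'\ge r^{n-1}f(U)$ a.e. on $\{J>0\}$.*

*Proof.* Let $r_1<r_2$ be differentiability points with $J(r_1)>0$. Let $c_0\ge0$ be the minimum of $f$ on $[U(r_2),U(r_1)]$. It suffices to prove
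$$J(r_2)\ge J(r_1)+c_0(r_2^n-r_1^n)/n .$$
If this fails, there is a function $j(r)=j_0+c_0(r^n-r_1^n)/n$ with $0<j_0<J(r_1)$ and $j(r_2)>J(r_2)$. Let $\psi$ be decreasing with $r^{n-1}|\psi'|^{p-1}=j$. Normalize it so that the smaller of the two endpoint values of $U-\psi$ is zero.

Let $d=d(x,\cdot)$. Put $\varphi=(\psi(d)-u)_+$ on $\{r_1\le d\le r_2\}$, and $\varphi=0$ elsewhere. Where $\varphi>0$ we have $U(r_2)\le u\le U(r_1)$, so $f(u)\ge c_0$. Applying (G1) to $\varphi j(d)d^{-n}$ gives $\int a(-\nabla\psi(d))\cdot\nabla\varphi\ge-c_0\int\varphi$. Hence
$$\int\big(a(-\nabla u)-a(-\nabla\psi(d))\big)\cdot\nabla\varphi\le0 ,$$
and $\varphi=0$. So $U\ge\psi$ on $[r_1,r_2]$, with equality at an endpoint. This contradicts $(U-\psi)'(r_1)<0<(U-\psi)'(r_2)$. ∎

Let $u_0=\inf u$. For $s\geq r$ the lemma gives $|U'(s)|\ge|U'(r)|(r/s)^{\alpha+1}$. Integrating in $s$,
$$r|U'|\le\alpha(U-u_0).\tag{13}$$
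Since $|U'|^p=J^{p'}r^{-k}$ and $J$ is monotone, the lemma also gives, in distributions,
$$\big(|U'|^p/p'\big)'+f(U)U'\ge-(n-1)|U'|^p/r.\tag{14}$$
Integrating (14) over $(r,\infty)$ and using (13),
$$\int_{u_0}^{U(r)}f\le C\,U(r)^pr^{-p}.\tag{15}$$

**Reduction to $u_0=0$.** Suppose $u_0>0$, and choose $x$ with $u(x)>u_0$. Then $J>0$ for large $r$. If $f(u_0)>0$, then $J\ge cr^n$ for large $r$, contradicting (13). So $f(u_0)=0$. This is impossible under (B), and under (A) it forces $f(u)\equiv0$.

In that case $u-u_0$ is positive, because $r^\alpha(U-u_0)$ is nondecreasing by (13). It solves the problem with $f=0$ and has infimum zero. The theorem for solutions with infimum zero excludes this, since it yields $f>0$ on the range. So we may assume $u_0=0$.

Now $\mathcal F$ is finite by (15). Under either hypothesis, $0\le tf(t)\le p^*\mathcal F(t)$ on the range of $u$. Equivalently, $0\le h\le F$ on the range of $b$, which is an interval unbounded above. With (2) this gives
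$$0\le S\le T\le P,\qquad t^{p'}F(t)\text{ is nondecreasing on the range of }b.\tag{16}$$
These properties survive two rescalings. Multiplying $b$ by $c$ multiplies $P$ by $c^p$. Multiplying both $b$ and $d$ by $c$ leaves $P$ unchanged.

Let $P^*(y)=\lim_{r\to0}\operatorname{ess\,sup}_{B(y,r)}P$, an upper semicontinuous function. For a given centre $x$ put
$$\beta(r)=\max_{\overline B(x,r)}b=U(r)^{-1/\alpha},\qquad Q=(\beta')^p+F(\beta).$$
Then (13), (15) and (14) become
$$\beta(r)/r\text{ is nonincreasing},\qquad F(\beta)\le C_0(\beta/r)^p,\tag{17}$$
$$(\beta^{-k}Q)'\ge-k\beta^{-k}(\beta')^p/r,\tag{18}$$
with $C_0$ structural. Moreover, for a.e. $r$,
$$Q(r)\le P^*(y)\quad\text{for some }y\in\overline B(x,r)\text{ with }b(y)=\beta(r).\tag{19}$$
To see this, take maximum points $y_j\to y$ for radii $r+\epsilon_j\downarrow r$. On a geodesic from $x$ to $y_j$ choose $z_j\in\overline B(x,r)$ with $d(z_j,y_j)\le\epsilon_j$. Then
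$$\beta(r+\epsilon_j)-\beta(r)\le b(y_j)-b(z_j)\le\epsilon_j\big(P^*(y)-F(b(y))+o(1)\big)^{1/p}.$$

**Lemma 6.** *For every $x$ and $r>0$ there is $y$ with $d(x,y)=r$ and $P^*(y)\ge P^*(x)$.*

*Proof.* Otherwise choose $t<P^*(x)$ larger than the maximum of $P^*$ on the sphere. Then $\varphi=(P-t)_+\mathbf 1_{B(x,r)}$ is admissible in (4). By (6), $\nabla\varphi=0$. So $\varphi=0$, a contradiction. ∎

## 5. Growth from an almost maximum of $P$

**Lemma 7.** *There is a structural $L\ge8\Theta$ with the following property. For every $\kappa\in(0,1)$ there are $\sigma,\delta\in(0,1)$, depending only on $\kappa,n,p,H$, such that if $\rho=b(y)$ and*

* *$P\le1$ a.e. in $B(y,6L\rho)$,*
* *$F(b)\le1-\kappa$ in $B(y,6L\rho)\cap\{b\ge\sigma\rho\}$,*
* *$P^*(y)\ge1-\delta$,*

*then $b\ge L\rho/2$ on $\{L\rho\le d(y,\cdot)\le2L\rho\}$.*

*Proof.* Rescale so that $\rho=1$. Write $d=d(y,\cdot)$ and $B=B(y,3L)$. On $B(y,6L)$ we have $H(\nabla b)\le1$, hence $b\le1+d$ and $H_0(Z)\le b$.

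*Step 1: it suffices to make $\langle1-T\rangle_B$ small.* Use $\varphi=(3L-d)_+$ in (3) and in (G1). This gives $n\int T\varphi\le\int_Bb$ and $\int_Bd\le n\int\varphi$. So the nonnegative function $q=(1+d-b)/L$ satisfies
$$\langle q\rangle_B\le1/L+3n\langle1-T\rangle_B .$$
If the conclusion fails at a point $z$, then $q(z)\ge1/2$. Since $|\nabla q|\le C/L$, (G2) gives $\langle q\rangle_B\ge c_1$, with $c_1>0$ structural and independent of $L$. Fix $L=\max\{8\Theta,2/c_1\}$. It remains to arrange $\langle1-T\rangle_B<c_1/(6n)$.

*Step 2: $P$ is close to $1$ on a set of definite size.* Put $w=1-P\ge0$. Below, $\sigma$ and then $\delta$ are taken small. On $B(y,6L)\cap\{b\ge\sigma,\ w<\kappa/2\}$ we have $\kappa/2\le S\le1$. By (6), on this set $b^{-k}Y=-\mathcal A\nabla w$, where $\mathcal A$ is uniformly elliptic with constants depending on $\kappa$ and $\sigma$. Put $\mathcal A=\mathrm{Id}$ elsewhere.

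On a ball $B(y,c)$ of structural radius, $\frac12\le b\le2$. There the ellipticity constants depend only on $\kappa$. By (4), the truncation $(2\delta-w)_+$ is a subsolution for $\mathcal A$ in this ball. It is at most $2\delta$, and its essential supremum near $y$ is at least $\delta$. By (G3) and (G2),
$$|\{w<2\delta\}\cap B(y,c)|\ge\theta|B|,\qquad\theta=\theta(\kappa)>0.\tag{20}$$

*Step 3: this set spreads over most of $B$.* Let $\Lambda$ equal $1$ on $(-\infty,\frac14]$, equal $0$ on $[\frac12,\infty)$, and be linear in between. Put
$$\chi=\Lambda\Big(\frac{\log b}{\log\sigma}\Big),\qquad\zeta=\Lambda\Big(1-\frac{\log(w+\delta)}{\log\delta}\Big),\qquad\xi=\chi\zeta .$$
Then $\xi=1$ on the set in (20). Also $\chi=0$ where $b\le\sqrt\sigma$, and $\zeta=0$ where $w+\delta\ge\sqrt\delta$.

Testing (1) with $u^{1-p}$ times the $p$-th power of a cutoff gives $\langle|\nabla\log b|^p\rangle_B\le C$. Hence $\langle|\nabla\chi|\rangle_B\le C/|\log\sigma|$.

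Choose $\eta$ supported in $B(y,5L)\cap\{b\ge\sigma\}$, equal to $1$ on $B\cap\{b\ge\sqrt\sigma\}$, with $|\nabla\eta|\le C_\sigma$. Use
$$\varphi=\eta^2\Big(\frac1{w+\delta}-\frac1{2\sqrt\delta}\Big)_+$$
in (4). Cauchy–Schwarz gives
$$\int_{\{w+\delta<2\sqrt\delta\}}\eta^2|\nabla\log(w+\delta)|^2+\int\varphi\,TN\le C_{\kappa,\sigma}|B| .$$
On $B\cap\{\xi>0\}$ we have $w<\sqrt\delta$, $\varphi\ge1/(2\sqrt\delta)$ and $T\ge\kappa/2$. Therefore
$$\langle\chi|\nabla\zeta|\rangle_B\le\frac{C_{\kappa,\sigma}}{|\log\delta|},\qquad\langle\xi(w+N)\rangle_B\le C_{\kappa,\sigma}\sqrt\delta .$$
By (20) and the Poincaré inequality, $\langle1-\xi\rangle_B\le C\theta^{-1}\langle|\nabla\xi|\rangle_B$. Since $1-T=w+N\in[0,1]$, we conclude that
$$\langle1-T\rangle_B\le\frac C{\theta|\log\sigma|}+C_{\kappa,\sigma}\Big(\frac1{|\log\delta|}+\sqrt\delta\Big).$$
As $\theta$ does not depend on $\sigma$, we can choose first $\sigma$ and then $\delta$ to make this as small as required. ∎

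The operator in (6) may degenerate where $F(b)$ is close to $1$. The next lemma deals with these levels.

**Lemma 8.** *Suppose that $P\le1$ a.e. in $B(x,R)$.*

*(i) There are structural $\kappa_0\in(0,1)$ and $C_1$ such that $F(b(z))\le1-\kappa_0$ whenever $z\in B(x,R/2)$ and $2b(x)\le b(z)\le R/C_1$.*

*(ii) Given $K>1$ and $\delta>0$, there are $\kappa\in(0,1)$ and $K'\geq4$, depending only on $K,\delta,n,p,H$, with the following property. If $F(b(x))\ge1-\kappa$ and $K'b(x)\le R$, then some $y\in B(x,K'b(x))$ satisfies $b(y)\ge Kb(x)$ and $P^*(y)\ge1-\delta$.*

*Proof.* By (19), $Q\le1$ and $\beta'\le1$ a.e. on $(0,R)$.

(i) Put $t=b(z)$ and suppose $F(t)>1-\kappa_0\ge\frac12$. By (16), $F\ge2^{-p'-1}$ on $[t,2t]$. Since $\beta(R/2)\ge t$, (17) forces $\beta(R/2)>2t$ when $C_1$ is large.

Let $\kappa_0\le\ell<1$, and consider the interval of radii on which $t<\beta<(1+\ell)t$. There $F(\beta)\ge1-(1+p')\ell$, so $(\beta')^p\le(1+p')\ell$. Also $\beta\le b(x)+r\le\beta/2+r$, so $\beta/r\le2$. For a small structural $\ell$, (18) gives
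$$Q'\ge k\frac{\beta'}\beta\Big(Q-\frac{\beta(\beta')^{p-1}}r\Big)\ge\frac k2\,\frac{\beta'}\beta$$
on this interval. Hence $1\ge F(t)+\frac k2\log(1+\ell)$. This is false if $\kappa_0$ is small enough.

(ii) Rescale so that $b(x)=1$, and let $\kappa\le\frac12$. By (16), $F(\beta)\ge(1-\kappa)\beta^{-p'}$. Then (17) gives $\beta^{p+p'}\ge r^p/(2C_0)$. Choose $K'\geq4$, independently of $\kappa$, so that $\beta(K'-1)\ge K$.

Put $\tau=\kappa^{1/p'}$, $s=\beta(\beta')^{p-1}$ and $\gamma=(\beta^{p'}-1+\kappa)^{1/p'}$. On $(0,K')$ the bound $Q\le1$ gives $s\le\gamma$. Since $\gamma^{p'-1}\gamma'=s^{p'-1}$, we get $\gamma'\le1$, and so $s\le r+\tau$. By (18),
$$\big(\beta^{-k}(1-Q)\big)'\le k\beta^{-k-1}\beta'\Big(\frac sr-1\Big)\le\frac{k\tau}r .$$
Also $1-Q\le1-F(\beta)\le\kappa+p'r$. Integrating from a point of $(\tau,2\tau)$, we find for a.e. $r\in(K'-1,K')$ that
$$1-Q(r)\le(1+K')^k\big(\kappa+2p'\tau+k\tau\log(K'/\tau)\big).$$
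This is at most $\delta$ when $\kappa$ is small. Now apply (19). ∎

**Proposition 9.** *There are structural $\delta_*\in(0,1)$ and $C_*$ with the following properties. Suppose that $P\le1$ a.e. in $B(x,R)$ and $P^*(x)\ge1-\delta_*$.*

*(i) If $R<\infty$, then $\sup_{B(x,R)}b\ge R/C_*$.*

*(ii) If $R=\infty$, there are points $y_j$ with $\rho_j=b(y_j)\to\infty$ such that $b\ge L\rho_j/2$ on $\{L\rho_j\le d(y_j,\cdot)\le2L\rho_j\}$. Every compact set lies in $B(y_j,L\rho_j)$ for large $j$.*

*Proof.* Choose the constants in the following order. Lemma 7 applied to $\kappa_0$ gives $\sigma_0,\delta_0$. Lemma 8(ii) applied to $K=2/\sigma_0$ and $\delta_0$ gives $\kappa_1,K'$. Lemma 7 applied to $\kappa_1$ gives $\sigma_1,\delta_1$. Put $\delta_*=\delta_1$ and $C_*=2C_1+8(K'+6L)$.

Assume that $b<R/C_*$ on $B(x,R)$; this is automatic if $R=\infty$. We claim that there are $i\in\{0,1\}$, $x'\in B(x,R/8)$ and $y_0\in B(x,R)$ such that
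$$d(x',y_0)\le K'b(y_0),\qquad P^*(y_0)\ge1-\delta_i,$$
$$F(b)\le1-\kappa_i\quad\text{on }B(x',R/8)\cap\{b\ge\sigma_ib(y_0)\}.$$
If $F(b)\le1-\kappa_1$ throughout $B(x,R/8)$, take $i=1$ and $x'=y_0=x$. Otherwise choose $x'\in B(x,R/8)$ with $F(b(x'))>1-\kappa_1$. Both parts of Lemma 8, applied in $B(x',R/2)$, then give the claim with $i=0$.

Suppose that $y_j\in B(x,R)$ has been chosen with
$$\rho_j:=b(y_j)\ge\rho_0,\qquad d(x',y_j)\le K'\rho_j,\qquad P^*(y_j)\ge1-\delta_i .$$
Since $\rho_j<R/C_*$, the ball $B(y_j,6L\rho_j)$ lies in $B(x',R/8)$. So Lemma 7 applies at $y_j$. By Lemma 6 there is $y_{j+1}$ with $d(y_j,y_{j+1})=L\rho_j$ and $P^*(y_{j+1})\ge1-\delta_i$. Lemma 7 gives $\rho_{j+1}\ge L\rho_j/2\ge2\rho_j$. Hence
$$d(x',y_{j+1})\le K'\rho_j+2\rho_{j+1}\le K'\rho_{j+1}.$$
The construction therefore continues indefinitely, and $\rho_j\to\infty$.

For finite $R$ this contradicts $\rho_j<R/C_*$, which proves (i). For $R=\infty$, the same induction gives $d(y_0,y_j)\le4\rho_j$. So $d(y_j,y_0)\le L\rho_j/2$, and (ii) follows. ∎

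## 6. End of the proof of Theorem 1

**$P$ is bounded.** We use a doubling argument in the manner of [25]. Fix $o\in X$ and put $D(x)=1+d(o,x)$. By (17), $b\le C_2D$ for some $C_2$. Let $C_3=3C_2C_*$.

Suppose $P^*(x)\ge C_3^p$, and put $R=C_3D(x)P^*(x)^{-1/p}\le D(x)$. Then $b\le2C_2D(x)$ on $B(x,R)$. If $P\le P^*(x)/(1-\delta_*)$ a.e. on this ball, Proposition 9(i) would give, after rescaling,
$$\sup_{B(x,R)}b\ge P^*(x)^{1/p}R/C_*=3C_2D(x),$$
which is false. So there is $x'$ with
$$P^*(x')>\frac{P^*(x)}{1-\delta_*},\qquad D(x')\le D(x)\big(1+C_3P^*(x)^{-1/p}\big).$$
Iterating gives a sequence along which $P^*$ grows geometrically while $D$ stays bounded. This contradicts the local boundedness of $P$. Hence $P\le C_3^p$.

**Rigidity.** Since $u$ is nonconstant, we may normalize $\operatorname{ess\,sup}P=1$. Take $y_j,\rho_j$ from Proposition 9(ii), and let $\eta_j$ be cutoffs across the corresponding annuli. On these annuli $b$ is comparable to $\rho_j$, and $|Y|\le Cb(|E|+1)$. Using $\eta_j^2$ in (4) and applying Young's inequality,
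$$\int\eta_j^2b^{-k}\big(|E|^2+TN\big)\le C\rho_j^{\,n-k}\to0 .$$
Thus $E=0$ and $TN=0$. Since $T>0$ where $\nabla b\ne0$, we have $(F-h)(b)\nabla b=0$ a.e. A primitive of the continuous function $F-h$ is therefore constant on the range of $b$, so $F=h$ there.

By (5), $T=P\equiv1$. By (2), $F=h=At^{-p'}$ on the range of $b$. Hence
$$\nabla Z=\mathrm{Id},\qquad b^{p'}=A+H_0(Z)^{p'} .$$

In (E) it follows that $Z=x-x_0$. Equation (3) says that $\int_\Omega\operatorname{div}(\varphi\,(x-x_0))=0$ for all $\varphi\in C_c^\infty(\mathbb R^n)$. So $\mathbf 1_\Omega$ is invariant under dilations about $x_0$, and $X$ is a cone with vertex $x_0$.

In (R), $Z$ is smooth, tangent to $\partial X$, and of at most linear growth. Its flow $\Phi_t$ is complete and multiplies distances by $e^t$. The contraction $\Phi_{-1}$ has a unique fixed point $x_0$, and $Z(x_0)=0$. Since
$$|\mathrm{Rm}|(x)=e^{-2t}|\mathrm{Rm}|(\Phi_{-t}x)\to0\qquad(t\to\infty),$$
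$X$ is flat. In the same way $\mathrm{II}=0$. A neighbourhood of $x_0$ is thus a Euclidean ball or half-ball, in which $Z=x-x_0$. The flow extends this isometry to all of $X$.

In both cases $x_0\in X$, so $A=b(x_0)^{p'}>0$ and $u$ is a bubble. The identity $h=At^{-p'}$ gives the formula for $f$ once the normalization is undone. ∎

## 7. Proof of Proposition 3

We use approximation and the sign of the second fundamental form, as in [2, 26]. Both assertions are local. Fix a point of $X$, and let $B_r$ denote the Euclidean or Riemannian balls around it.

**Approximation.** In (E), let $D=\Omega\cap B_4$, and let $D_j$ be smooth bounded convex domains decreasing to $D$. Let $\mathcal V_j$ be the mollification of $H^p/p$ at scale $1/j$. In (R), let $D_j=D$ be a smooth compact connected domain of $X$ containing $B_4$, and let $\mathcal V_j(\xi)=(j^{-2}+|\xi|^2)^{p/2}/p$.

Put $a_j=\nabla\mathcal V_j$. The eigenvalues of $Da_j(\xi)$ are comparable to $(j^{-2}+|\xi|^2)^{(p-2)/2}$, uniformly in $j$. The Sobolev and Poincaré constants of $D_j$ are also uniform.

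Take a cutoff $\chi$ equal to $1$ on $B_2$ and supported in $B_3$. Put $G=(1-\chi)W$ and $\tilde g=\chi g+W\cdot\nabla\chi$ on $D$, and extend both by zero. Then
$$\int_DW\cdot\nabla\varphi=\int_D(G\cdot\nabla\varphi-\tilde g\varphi)\qquad\text{for all }\varphi\in W^{1,p}(D).$$
Approximate $G$ in $L^{p'}$ by smooth fields $G_j$ compactly supported in the interior of $D\setminus B_1$. Approximate $\tilde g$ in $L^{p'}$ by smooth $g_j$ that have mean zero on $D_j$ and are uniformly bounded on $B_1$.

Let $w_j$ be the mean-zero minimizer of
$$z\mapsto\int_{D_j}\mathcal V_j(\nabla z)-(\omega+G_j)\cdot\nabla z+g_jz .$$
It is smooth up to the boundary by [24] and Schauder theory, and it is bounded in $W^{1,p}(D_j)$ uniformly in $j$. The field $W_j=a_j(\nabla w_j)-\omega$ is tangent to $\partial D_j$, and $\operatorname{div}W_j=g_j$ in $B_1$.

Extend $w|_D$ to a $W^{1,p}$ function on $D_1$. Testing both equations with $w_j-w$ gives
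$$\int_{D_j}\big(a_j(\nabla w_j)-a_j(\nabla w)\big)\cdot\nabla(w_j-w)\to0 .$$
Hence $W_j\to W$ in measure on $D$.

**Uniform estimates.** For $\varphi\ge0$ supported in $B_1$, the divergence theorem gives
$$\mathfrak B(W_j,\varphi)=-\int_{\partial D_j}\varphi\,\mathrm{II}(W_j,W_j)\le0,\tag{21}$$
where $\mathfrak B$ is integrated over $D_j$. Since $\nabla W_j=Da_j\nabla^2w_j$, we have $\operatorname{tr}[(\nabla W_j)^2]\ge c|\nabla W_j|^2$.

Put
$$\pi_j=\max\{K,\ \mathcal V_j(\nabla w_j)-\omega\cdot\nabla w_j\}^{1/p'},$$
with $K\geq1$ so large that the second entry exceeds $K$ only where $|\nabla w_j|\ge1$. Then $\pi_j$ is comparable to $1+|W_j|$, and $\nabla\pi_j$ is a nonnegative multiple of $\nabla^2w_j\,W_j$. It follows that
$$\nabla_{W_j}W_j\cdot\nabla\pi_j\ge0,\qquad|\nabla\pi_j|\le C|\nabla W_j| .$$
Using $\varphi=\eta^2\pi_j^s$ in (21), we obtain for all $s\ge0$
$$\int\eta^2\pi_j^s|\nabla W_j|^2\le C(1+s)^2\int(\eta^2+|\nabla\eta|^2)\,\pi_j^{s+2}.$$
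Moser iteration bounds $\pi_j$ on $D_j\cap B_{3/4}$ by a constant times its $L^1$ norm, which is uniformly bounded. The case $s=0$ then bounds $W_j$ in $W^{1,2}(D_j\cap B_{1/2})$. This proves the regularity of $W$.

**Passage to the limit in (21).** Let $\varphi\geq0$ be supported in $B_{1/2}$. The terms containing $\nabla\varphi$ converge, because $W_j\to W$ strongly in $L^2$, $\nabla W_j\to\nabla W$ weakly in $L^2$, and $|D_j\setminus D|\to0$.

Write $q(W_j)$ for the coefficient of $\varphi$ in $\mathfrak B$; it is bounded below uniformly in $j$. Let $0\le\vartheta\le1$ be a cutoff supported in the interior of $X$. By smoothing, $\mathfrak B(\cdot,\varphi\vartheta)$ vanishes on all bounded $W^{1,2}$ fields. Hence $\int\varphi\vartheta\,q(W_j)\to\int\varphi\vartheta\,q(W)$. Also
$$\int\varphi(1-\vartheta)\,q(W_j)\ge-C\int_{D_j}\varphi(1-\vartheta).$$
Letting $j\to\infty$ and then $\vartheta\uparrow1$ gives $\mathfrak B(W,\varphi)\le0$. A partition of unity completes the proof. ∎

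## References

1. G. Ciraolo, R. Corso, A. Roncoroni, *Classification and non-existence results for weak solutions to quasilinear elliptic equations with Neumann or Robin boundary conditions*, arXiv preprint, March 2020.
2. G. Ciraolo, A. Figalli, A. Roncoroni, Geom. Funct. Anal. 30 (2020).
3. B. Gidas, J. Spruck, Comm. Pure Appl. Math. 34 (1981).
4. L. Caffarelli, B. Gidas, J. Spruck, Comm. Pure Appl. Math. 42 (1989).
5. G. Bianchi, Comm. Partial Differential Equations 22 (1997).
6. Y. Y. Li, L. Zhang, J. Anal. Math. 90 (2003).
7. J. Serrin, H. Zou, Acta Math. 189 (2002).
8. G. Catino, D. Monticelli, A. Roncoroni, *On the critical $p$-Laplace equation*, Adv. Math. 433 (2023).
9. Q. Ou, *On the classification of entire solutions to the critical $p$-Laplace equation*, Math. Ann. (2025).
10. Y. R.-Y. Zhang, *Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality*, arXiv:2608.09113.
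11. P. Le, *Critical anisotropic $p$-Laplace equations without finite energy: classification and a Schoen-type Harnack inequality*, arXiv:2610.00337.
12. *Rigidity for the critical $p$-Laplace equation on Riemannian manifolds*, arXiv:2612.13249.
13. *Sharp Liouville dichotomy and rigidity at the Sobolev critical threshold*, arXiv:2612.10688.
14. L. Chen, W. Dai, C. Gui, Y. Luo, *Liouville theorems for $p$-Laplacian equations in convex cones without finite-energy condition*, arXiv:2605.29281.
15. *Critical $p$-Laplace equation on complete manifolds with convex boundary*, arXiv:2612.03096.
16. Y. Y. Li, M. Zhu, *Uniqueness theorems through the method of moving spheres*, Duke Math. J. 80 (1995).
17. B. Ou, Differential Integral Equations 9 (1996).
18. J. F. Escobar, Comm. Pure Appl. Math. 43 (1990).
19. B. Nazaret, Nonlinear Anal. 65 (2006).
20. Y. Zhou, *Classification theorem for positive critical points of Sobolev trace inequality*, preprint, 2024.
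21. G. Ciraolo, A. Farina, C. Polvara, *Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function approach*, preprint, 2024.
22. B.-X. Han, *Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds*, Adv. Math. 373 (2020).
23. L. Saloff-Coste, *Aspects of Sobolev-Type Inequalities*, Cambridge Univ. Press, 2002.
24. G. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988).
25. P. Poláčik, P. Quittner, P. Souplet, Duke Math. J. 139 (2007).
26. A. Cianchi, V. Maz'ya, Arch. Ration. Mech. Anal. 229 (2018).
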